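\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}P^2}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\hsys}{hsys}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\arcosh}{arcosh}

\title[Areas of balls and the Loewner inequality]{Sharp area bounds for balls in surfaces and the Loewner inequality in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a closed Riemannian surface of nonpositive Euler characteristic. We prove that its universal cover contains, for every radius, a ball at least as large as the balls of a constant curvature metric of the same total area. This is the two-dimensional case of conjectures of Gromov and Guth. For the projective plane the argument yields a local form of Pu's inequality. By the same method we show that Loewner's systolic inequality holds in every positive genus, and we prove Gromov's conjecture on balls for all uniformly contractible surfaces.
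\end{abstract}
\maketitle

\section{Introduction}
\subsection{Areas of balls}
Let $(M,g)$ be a closed Riemannian surface other than the sphere. Its \emph{systole} $\sys(M)$ is the least length of a noncontractible loop. We attach to $M$ the comparison curvature
\[
k(M):=\begin{cases}
2\pi\chi(M)/\Area(M)&\text{if }\chi(M)\le 0,\\
\pi^2/\sys(M)^2&\text{if }M=\RP.
\end{cases}
\]
If $g$ has constant curvature, then this curvature equals $k(M)$. Let $V_k(R)$ be the area of a ball of radius $R$ in the complete simply connected surface of constant curvature~$k$.

Gromov conjectured in~\cite{Gro86} that large manifolds, such as universal covers of closed aspherical manifolds, contain balls of at least Euclidean volume at every scale. For tori this is known as the generalized Geroch conjecture. Guth proposed a hyperbolic counterpart, the generalized Schoen conjecture: \emph{if a metric on a closed hyperbolic manifold has at most the hyperbolic volume, then its universal cover contains balls of at least hyperbolic volume at every scale.} See~\cite{Gut10} for both problems. Our main result settles them for surfaces.

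\begin{Thm}\label{thm:balls}
Let $M$ be a closed Riemannian surface other than the sphere and let $R>0$. If $M=\RP$ assume $R\le\sys(M)$. Then the universal cover of $M$ contains a ball $B$ of radius $R$ with
\[
\Area(B)\ge V_{k(M)}(R).
\]
Unless $M$ has constant curvature, $B$ can be chosen so that the inequality is strict.
\end{Thm}

For $\chi(M)\le0$ the two limiting cases are classical. As $R\to0$ one recovers the Gauss--Bonnet bound on the minimum of the curvature. As $R\to\infty$ one recovers the sharp bounds on the asymptotic volume of tori, \cite{BI95}, and on the volume entropy,~\cite{Kat82}. For fixed $R$, Gromov obtained $3R^2$ in place of $\pi R^2$ in \cite[Section~5.2]{Gro83}. Guth proved nonsharp versions of both conjectures in all dimensions in~\cite{Gut11}. Karam~\cite{Kar15} obtained the hyperbolic bound for all $R\ge1$ on surfaces whose area is a small fraction of the hyperbolic one.

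For $M=\RP$ and $R=\sys(M)/2$ the ball $B$ embeds into $M$, and $V_{k(M)}(R)$ is the area $\frac2\pi\sys(M)^2$ of a hemisphere. Thus the area required by the Pu inequality,~\cite{Pu52}, is already present in a single ball. Moreover the comparison with the hemisphere, including its rigidity, persists at all smaller scales.

\subsection{The Loewner inequality}
Loewner proved that every Riemannian $2$-torus satisfies
\begin{equation}\label{eq:loewner}
\sys(M)^2\le\tfrac{2}{\sqrt3}\Area(M),
\end{equation}
with equality only for flat hexagonal tori. By~\cite{Bav86} the Klein bottle satisfies~\eqref{eq:loewner} with the smaller constant $\frac{\pi}{2\sqrt2}$. It is an old question whether \eqref{eq:loewner} holds for surfaces of every higher genus, see for instance~\cite{CK03}. Gromov proved it for genus above~$50$, and he obtained the constant $\frac43$ for all aspherical surfaces, \cite{Gro83}. Katz--Sabourau treated genus at least~$20$ in~\cite{KS05}, genus two in~\cite{KS06} and nonpositively curved metrics in~\cite{KS24}. Li--Su lowered the bound on the genus to~$18$ in~\cite{LS24}.

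We answer the question in a stronger, homological form. Let $\hsys(M)$ be the least length of a loop which is nontrivial in $H_1(M;\Z_2)$, so that $\sys(M)\le\hsys(M)$.

\begin{Thm}\label{thm:sys}
Every closed Riemannian surface $M$ of Euler characteristic $\chi<0$, orientable or not, satisfies
\begin{equation}\label{eq:sys}
\hsys(M)^2\le\frac{2\arcosh^2(1+|\chi|)}{\pi|\chi|}\cdot\Area(M).
\end{equation}
\end{Thm}

Writing $1+|\chi|=\cosh t$, the constant becomes $2t^2/(\pi(\cosh t-1))$, so it decreases as $|\chi|$ grows. The following table compares its first values with the constants of Loewner and Bavard. All entries are rounded up.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c||c|c|c|}
\hline
torus&Klein bottle&$\chi=-1$&$\chi=-2$&$\chi=-4$\\ \hline
$1.155$&$1.111$&$1.105$&$0.990$&$0.837$\\ \hline
\end{tabular}
\end{center}

\begin{Cor}
Every closed Riemannian surface other than $S^2$ and $\RP$ satisfies~\eqref{eq:loewner}. Equality holds only for flat hexagonal tori.
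\end{Cor}

For large genus $\gamma$ the constant in \eqref{eq:sys} is asymptotic to $\log^2\gamma/(\pi\gamma)$. This is the asymptotic bound found in~\cite{KS05} for the ordinary systole. For the homological systole the order of magnitude is due to Gromov, \cite{Gro96}. We do not claim that \eqref{eq:sys} is optimal for any given $\chi$.

\subsection{Open surfaces}
Gromov's conjecture is not restricted to spaces with a cocompact group action. A complete surface is \emph{uniformly contractible} if for every $r$ there is $r'$ such that each ball of radius $r$ is contractible within the concentric ball of radius~$r'$. The \emph{Urysohn width} of a surface is the infimum of those $w$ for which there is a continuous map to a graph with fibers of diameter at most~$w$.

\begin{Thm}\label{thm:open}
Let $M$ be a complete simply connected Riemannian surface, $R>0$ and $\varepsilon\in(0,1)$. Assume that all balls of radius $R$ in $M$ have area at most $(1-\varepsilon)\pi R^2$. Then $M$ has Urysohn width at most $4R/\varepsilon$, and $M$ is not uniformly contractible.
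\end{Thm}

In particular $\sup_x\Area(B(x,R))\ge\pi R^2$ for every uniformly contractible surface and every~$R$. In~\cite{Gut17} a width bound is proved in all dimensions and for arbitrary topology, provided the balls have a sufficiently small fraction of the Euclidean volume. The point of Theorem~\ref{thm:open} is the threshold $\pi R^2$, which is optimal.

\subsection{Outline of the proofs}
Our argument loosely resembles Creutz's proof of the rigidity of the Pu inequality,~\cite{Cre20b}, which builds on~\cite{Cre20a}. There the comparison with the hemisphere is made by a map whose behaviour along each great arc is governed by one-dimensional monotone transport. Rigidity is obtained by differentiating this transport. Our comparison also involves monotone transport, but our inequality goes in the opposite direction. Accordingly our map is injective, is short only along radii, and expands area on average.

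Write $g=\rho^2g_0$ with $g_0$ of constant curvature. On every $g_0$-geodesic issuing from a point $x$ we transport Lebesgue measure monotonically onto the length measure of~$g$. Together these transports map a model ball injectively into $B(x,R)$. For an individual $x$ we have no useful bound on the Jacobian $J$ of this map. However the transports form a flow with an invariant probability measure~$\nu$, and as a function of the radius the mean $u=\int\log J\dd\nu$ satisfies
\[
u''+e^{-2u}\le0.
\]
The model planes give solutions of the corresponding equation, and Theorem~\ref{thm:balls} follows from the maximum principle.

If we measure the image of the same map by $g_0$ instead of $g$, we obtain \eqref{eq:sys} for the ordinary systole. Cutting along short separating loops and pasting in hemispheres then gives the homological version without loss in the constant. For Theorem~\ref{thm:open} the invariant measure is replaced by the measure on the chords of a rectangle.

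Several ingredients have a history. Averaging over the geodesics of a conformal model goes back to Loewner and Pu, and in negative curvature to Katok~\cite{Kat82}. Areas of discs are averaged over the geodesic flow in~\cite{KS24}. Our estimate for $J$ is a relative of the Berger--Kazdan inequality,~\cite{BK80}, and of the inequalities studied by Tabachnikov in~\cite{Tab11}. The capping of short loops in order to pass to homological systoles is due to Gromov,~\cite{Gro96}.

\subsection{Organization}
Section~\ref{sec:prelim} contains a comparison lemma, the transport flow and the gluing construction. In Section~\ref{subsec:reduction} we reduce Theorem~\ref{thm:balls} to a proposition on the mean Jacobian, which is proved in Section~\ref{subsec:jacobian}. Theorem~\ref{thm:sys} is the subject of Section~\ref{sec:sys}, and Theorem~\ref{thm:open} that of Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}
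Surfaces are connected and balls are open. Metrics are smooth unless stated otherwise.

\subsection{Model planes}
For $k\in\R$ let $\sn_k$ be the solution of $y''+ky=0$ with $y(0)=0$ and $y'(0)=1$. Then $V_k(R)=2\pi\int_0^R\sn_k(s)\dd s$ as long as $\sn_k>0$ on $(0,R)$. Since $(\sn_k')^2+k\sn_k^2=1$, we have
\begin{equation}\label{eq:model}
(\log\sn_k)''=-\frac1{\sn_k^2}
\end{equation}
on such an interval, whatever the value of $k$.

\begin{Lem}\label{lem:comparison}
Let $L\in(0,\infty]$ and assume $\sn_k>0$ on $(0,L)$. Let $u\in C^2(0,L)$ satisfy $u''+e^{-2u}\le0$. If $u-\log\sn_k$ tends to $0$ as $s\to0$ and to $+\infty$ as $s\to L$, then $u\ge\log\sn_k$ on $(0,L)$.
\end{Lem}
\begin{proof}
Otherwise $w:=u-\log\sn_k$ attains a negative minimum in $(0,L)$. By~\eqref{eq:model}, at this point $w''\le(1-e^{-2w})/\sn_k^2<0$, which is impossible.
\end{proof}

\subsection{Monotone transport along geodesics}\label{subsec:transport}
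Let $(M,g)$ be a closed surface other than the sphere. By uniformization $g=\rho^2g_0$, where $\rho$ is smooth and positive and $g_0$ has constant curvature $\kappa\in\{-1,0,1\}$. Let $SM$ be the unit tangent bundle of~$g_0$, with fibers $S_x$, geodesic flow $\varphi_t$ and Liouville probability measure~$\lambda$. We regard $\rho$ also as a function on $SM$ and set
\[
\bar\rho:=\int_{SM}\rho\dd\lambda,\qquad \nu:=\frac{\rho}{\bar\rho}\cdot\lambda.
\]
Let $\mu$ be the projection of the probability measure $\nu$ to $M$. As $\rho$ is constant on fibers, every continuous function $f$ on $SM$ satisfies
\begin{equation}\label{eq:fibers}
\int_M\int_{S_x}f(v)\dd v\dd\mu(x)=2\pi\int_{SM}f\dd\nu,
\end{equation}
where $\mathrm{d}v$ denotes angular measure. If $\kappa=-1$, then the Cauchy--Schwarz inequality and the Gauss--Bonnet formula give
\begin{equation}\label{eq:CS}
\bar\rho^2\le\int_{SM}\rho^2\dd\lambda=\frac{\Area(M,g)}{2\pi|\chi(M)|}.
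\end{equation}

For $v\in SM$ let $F_v(t):=\int_0^t\rho(\varphi_\tau v)\dd\tau$. This is the $g$-length of the $g_0$-geodesic with initial vector $v$ up to time $t$. Set
\[
T(v,s):=F_v^{-1}(s),\qquad \psi_sv:=\varphi_{T(v,s)}v.
\]
Thus $T(v,\cdot)$ is the monotone transport map from $\mathrm{d}s$ to $\rho(\varphi_tv)\dd t$ which fixes~$0$.

\begin{Lem}\label{lem:flow}
The maps $\psi_s$ form a smooth flow which preserves $\nu$. Furthermore
\begin{equation}\label{eq:T}
T(v,s)=\int_0^s\frac{\mathrm{d}\sigma}{\rho(\psi_\sigma v)}\qquad\text{and}\qquad\int_{SM}T(v,s)\dd\nu(v)=\frac{s}{\bar\rho}.
\end{equation}
\end{Lem}
\begin{proof}
Differentiating $F_v(T(v,s))=s$ gives the first formula. Hence $\psi$ is the flow of $G/\rho$, where $G$ generates $\varphi$. As $G$ is divergence free with respect to $\lambda$, the field $G/\rho$ is divergence free with respect to $\rho\lambda$. The second formula follows from the first, from the invariance of $\nu$ and from $\int\rho^{-1}\dd\nu=1/\bar\rho$.
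\end{proof}

\subsection{Gluing hemispheres}
Let $c$ be a simple closed geodesic of length $\ell$ which separates a closed surface $M$ into compact pieces $N_1$ and $N_2$, neither of them a disc. Let $H$ be the round hemisphere with equator of length $\ell$, and let $M_i$ be obtained by gluing $H$ to $N_i$ along~$c$. In Fermi coordinates along $c$ one sees that $M_i$ is a smooth surface with a continuous Riemannian metric.

\begin{Lem}\label{lem:glue}
We have $\Area(M_1)+\Area(M_2)=\Area(M)+\ell^2/\pi$, and $\hsys(M_i)\ge\hsys(M)$ for $i=1,2$.
\end{Lem}
\begin{proof}
The first claim holds because $\Area(H)=\ell^2/2\pi$. Consider a piecewise smooth loop which is nontrivial in $H_1(M_i;\Z_2)$. Changing its length arbitrarily little, we may assume that it is transverse to $c$. Replace each of its arcs in $H$ by a shortest equatorial arc with the same endpoints. This preserves the homotopy class, does not increase the length, and produces a loop in $N_i$. As $H$ is a disc, the inclusion $N_i\to M_i$ extends to a continuous map $M\to M_i$. So the new loop is nontrivial in $H_1(M;\Z_2)$ as well.
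\end{proof}

\section{Proof of Theorem~\ref{thm:balls}}
\subsection{Reduction to the mean Jacobian}\label{subsec:reduction}
We keep the notation of Section~\ref{subsec:transport} and write $k:=k(M)$. Set $R_0:=\sys(M)$ if $\kappa=1$ and $R_0:=\infty$ otherwise. If $\kappa=1$, then every $g_0$-geodesic of $g_0$-length $\pi$ is a noncontractible loop. Hence $F_v(\pi)\ge R_0$, and therefore
\begin{equation}\label{eq:half}
T(v,s)<\pi\qquad\text{for }\kappa=1\text{ and }s<R_0.
\end{equation}
So in all three cases the function
\[
J(v,s):=\rho(\psi_sv)\cdot\sn_\kappa T(v,s)
\]
is smooth and positive on $SM\times(0,R_0)$.

Let $X$ be the universal cover of $M$, with the lifts of $g$ and $g_0$. For $x\in M$ choose a lift $\tilde x\in X$ and identify the tangent planes at $x$ and $\tilde x$. For a finite radius $R\le R_0$ define
\[
m_x:S_x\times(0,R)\to X,\qquad m_x(v,s):=\exp^{g_0}_{\tilde x}\big(T(v,s)\,v\big),
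\]
and denote the image of $m_x$ by $D(x,R)$.

\begin{Lem}\label{lem:map}
The set $D(x,R)$ lies in the $g$-ball $B(\tilde x,R)$, and
\begin{align}
\Area_{g_0}D(x,R)&=\int_{S_x}\int_0^{T(v,R)}\sn_\kappa(t)\dd t\dd v,\label{eq:area0}\\
\Area_{g}D(x,R)&=\int_{S_x}\int_0^RJ(v,s)\dd s\dd v.\label{eq:area}
\end{align}
\end{Lem}
\begin{proof}
The curves $m_x(v,\cdot)$ start at $\tilde x$ and have unit speed with respect to $g$. This gives the inclusion. In geodesic polar coordinates of $g_0$ the set $D(x,R)$ is given by $0<t<T(v,R)$. These coordinates are injective on this range, by \eqref{eq:half} if $\kappa=1$. The area elements of $g_0$ and $g$ are $\sn_\kappa(t)\dd t\dd v$ and $\rho(\varphi_tv)^2\sn_\kappa(t)\dd t\dd v$. This proves~\eqref{eq:area0}, and \eqref{eq:area} follows by substituting $s=F_v(t)$.
\end{proof}

\begin{Pro}\label{pro:jacobian}
For every $s\in(0,R_0)$ we have
\[
\int_{SM}\log J(v,s)\dd\nu(v)\ge\log\sn_k(s).
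\]
\end{Pro}

We first show how this implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
By Jensen's inequality and Proposition~\ref{pro:jacobian},
\begin{equation}\label{eq:jensen}
\int_{SM}J(v,s)\dd\nu(v)\ge\exp\Big(\int_{SM}\log J(v,s)\dd\nu(v)\Big)\ge\sn_k(s).
\end{equation}
Together with Lemma~\ref{lem:map} and \eqref{eq:fibers} this gives
\begin{equation}\label{eq:mean}
\int_M\Area_gB(\tilde x,R)\dd\mu(x)\ge2\pi\int_0^R\int_{SM}J(v,s)\dd\nu(v)\dd s\ge V_k(R).
\end{equation}
The first claim follows, as $\mu$ is a probability measure.

Assume now that no ball of radius $R$ has area larger than $V_k(R)$. Then equality holds in \eqref{eq:mean}, and by continuity it holds in \eqref{eq:jensen} for all $s\in(0,R)$. The measure $\nu$ has full support, so the equality case of Jensen's inequality gives
\[
J(v,s)=\sn_k(s)=s+O(s^3)
\]
for every $v\in SM$. On the other hand fix $v$ and set $r(s):=\rho(\psi_sv)$. By \eqref{eq:T} and $\sn_\kappa(t)=t+O(t^3)$ we have
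\begin{equation}\label{eq:taylor}
J(v,s)=r(s)\int_0^s\frac{\mathrm{d}\sigma}{r(\sigma)}+O(s^3)=s+\frac{r'(0)}{2r(0)}\,s^2+O(s^3).
\end{equation}
Hence $r'(0)=\mathrm{d}\rho(v)/\rho(v)$ vanishes for every $v$. So $\rho$ is constant and $g$ has constant curvature.
\end{proof}

\subsection{The differential inequality}\label{subsec:jacobian}
For $s\in(0,R_0)$ set
\[
u(s):=\int_{SM}\log J(v,s)\dd\nu(v).
\]
As $SM$ is compact, $u$ is smooth and we may differentiate under the integral sign.

\begin{Lem}\label{lem:ode}
We have $u''+e^{-2u}\le0$ on $(0,R_0)$, and $u(s)-\log s\to0$ as $s\to0$.
\end{Lem}
\begin{proof}
The second claim follows from \eqref{eq:taylor}, which holds uniformly in $v$. For the first write $f:=\log\sn_\kappa$. Since $\psi$ preserves $\nu$,
\begin{equation}\label{eq:u}
u(s)=\int\log\rho\dd\nu+\int f(T(v,s))\dd\nu(v).
\end{equation}
We differentiate using \eqref{eq:T} and then substitute $w=\psi_sv$:
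\[
u'(s)=\int\frac{f'(T(v,s))}{\rho(\psi_sv)}\dd\nu(v)=\int\frac{f'(T(\psi_{-s}w,s))}{\rho(w)}\dd\nu(w).
\]
By \eqref{eq:T} we have $T(\psi_{-s}w,s)=\int_{-s}^0\rho(\psi_\sigma w)^{-1}\dd\sigma$, and the derivative of this expression in $s$ is $1/\rho(\psi_{-s}w)$. Differentiating again, substituting back and using \eqref{eq:model}, we get
\[
-u''(s)=\int\frac{\mathrm{d}\nu(v)}{\rho(v)\,\rho(\psi_sv)\,\sn_\kappa^2T(v,s)}.
\]
By \eqref{eq:u} and the invariance of $\nu$, the logarithm of the last integrand has mean $-2u(s)$. So Jensen's inequality gives $-u''(s)\ge e^{-2u(s)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:jacobian}]
First let $\kappa\in\{0,1\}$. Fix $L\in(0,R_0)$ and set $k':=\pi^2/L^2$. As $s\to L$ the function $u$ stays bounded, while $\log\sn_{k'}$ tends to $-\infty$. By Lemmas~\ref{lem:ode} and~\ref{lem:comparison} we have $u\ge\log\sn_{k'}$ on $(0,L)$. The claim follows because $k'\to k$ as $L\to R_0$.

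Now let $\kappa=-1$. For $s\ge\max\rho$ we have $T(v,s)\ge1$, and hence $\sinh T(v,s)\ge\frac14e^{T(v,s)}$. So \eqref{eq:u} and \eqref{eq:T} give
\[
u(s)\ge\frac{s}{\bar\rho}+\int\log\rho\dd\nu-\log4.
\]
For $0<h<1/\bar\rho$ we have $\sn_{-h^2}(s)=\sinh(hs)/h$, and therefore $u-\log\sn_{-h^2}\to+\infty$ as $s\to\infty$. By Lemmas~\ref{lem:ode} and~\ref{lem:comparison},
\[
u(s)\ge\log\frac{\sinh(hs)}{h}\qquad\text{for all }s>0.
\]
By continuity this also holds for $h=1/\bar\rho$. By \eqref{eq:CS} we have $\sqrt{-k}\le1/\bar\rho$, so we may take $h=\sqrt{-k}$.
\end{proof}

\begin{Rem}
The dimension matters only for uniformization. Let $g=\rho^2g_0$ on a closed $n$-manifold, with $g_0$ flat or hyperbolic. Then \eqref{eq:area} holds with $J^{n-1}$ in place of $J$, Lemma~\ref{lem:ode} is unchanged, and $\int J^{n-1}\dd\nu\ge e^{(n-1)u}$. Inequality \eqref{eq:CS} becomes $\bar\rho^n\le\Vol(g)/\Vol(g_0)$. Hence the generalized Geroch and Schoen conjectures hold in every dimension within the conformal classes of the model metrics.
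\end{Rem}

\section{Systolic inequalities}\label{sec:sys}
It is convenient to work with the \emph{Euler genus} $e:=2-\chi$, which is additive under connected sums. Set
\[
a(1):=\frac2\pi,\qquad a(2):=\frac\pi4,\qquad a(e):=\frac{\pi(e-2)}{2\arcosh^2(e-1)}\quad\text{for real }e>2.
\]
For $e\ge3$ the constant in \eqref{eq:sys} is $1/a(e)$.

\subsection{Noncontractible loops}
\begin{Pro}\label{pro:sys}
Every closed Riemannian surface $M$ of Euler genus $e\ge1$ satisfies $\Area(M)\ge a(e)\sys(M)^2$.
\end{Pro}
\begin{proof}
Set $R:=\sys(M)/2$. A nontrivial deck transformation moves every point of $(X,g)$ by at least $2R$. So every $g$-ball of radius $R$ in $X$ projects injectively to~$M$. For $e=1,2$ the claim therefore follows from Theorem~\ref{thm:balls}.

Let $e\ge3$, so that $\kappa=-1$. By Lemma~\ref{lem:map} the set $D(x,R)$ projects injectively to $M$ as well. Hence its $g_0$-area is at most that of $M$. By \eqref{eq:area0} this means
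\[
\int_{S_x}\big(\cosh T(v,R)-1\big)\dd v\le2\pi(e-2)\qquad\text{for all }x\in M.
\]
We integrate over $x$ with respect to $\mu$. Using \eqref{eq:fibers}, \eqref{eq:T} and the convexity of $\cosh$, we obtain
\[
\cosh\frac{R}{\bar\rho}\le\int_{SM}\cosh T(v,R)\dd\nu(v)\le e-1.
\]
Together with \eqref{eq:CS} this gives
\[
\sys(M)^2=4R^2\le4\bar\rho^2\arcosh^2(e-1)\le\frac{\Area(M)}{a(e)}.\qedhere
\]
\end{proof}

\subsection{Cutting and pasting}
The next lemma shows that the function $a$ leaves room for two hemispheres at every cut.

\begin{Lem}\label{lem:subadd}
For integers $e_1,e_2\ge1$ we have $a(e_1)+a(e_2)\ge a(e_1+e_2)+\frac1\pi$.
\end{Lem}
\begin{proof}
The claim says that $b:=a-\frac1\pi$ is subadditive. For this it suffices that $b(e)/e$ is nonincreasing. First,
\[
b(1)=\frac1\pi>\frac\pi8-\frac1{2\pi}=\frac{b(2)}2.
\]
For real $e>2$ write $e-1=\cosh t$ with $t>0$. Then $a(e)=\pi(\cosh t-1)/2t^2$, so $a$ is continuous on $[2,\infty)$. Furthermore
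\[
a'(e)=\frac{\pi}{2t^2}-\frac{\pi(e-2)}{t^3\sinh t}.
\]
Since $e(e-2)=\sinh^2t$, it follows that
\[
e\,b'(e)-b(e)=\frac1\pi-\pi\cdot\frac{\sinh t-t}{t^3}\le\frac1\pi-\frac\pi6<0.
\]
So $b(e)/e$ decreases on $[2,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sys}]
We show by induction on $e\ge1$ that
\begin{equation}\label{eq:induction}
\Area(M)\ge a(e)\hsys(M)^2
\end{equation}
for all closed Riemannian surfaces of Euler genus $e$. Once \eqref{eq:induction} is known for smooth metrics on a surface, it extends to continuous ones by uniform approximation.

Scale $M$ so that $\hsys(M)=1$. If $\sys(M)=1$, which is automatic for $e=1$, then \eqref{eq:induction} is Proposition~\ref{pro:sys}. Otherwise let $c$ be a shortest noncontractible loop. It is a simple closed geodesic of length $\ell<1$. Hence it is trivial in $H_1(M;\Z_2)$ and separates~$M$. Neither side is a disc, because $c$ is noncontractible. So the surfaces $M_1$ and $M_2$ of Lemma~\ref{lem:glue} have Euler genera $e_1,e_2\ge1$ with $e_1+e_2=e$. That lemma, the induction hypothesis and Lemma~\ref{lem:subadd} give
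\[
\Area(M)=\Area(M_1)+\Area(M_2)-\frac{\ell^2}{\pi}\ge a(e_1)+a(e_2)-\frac1\pi\ge a(e).\qedhere
\]
\end{proof}

\section{Open surfaces}\label{sec:open}
In this section $M$ is a complete simply connected Riemannian surface.

\subsection{Quadrilaterals}
A \emph{$W$-wide quadrilateral} is a Jordan curve in $M$ which is divided into four consecutive arcs, called sides, such that opposite sides have distance at least $W>0$.

\begin{Pro}\label{pro:quad}
If $M$ contains a $W$-wide quadrilateral, then for every $R>0$ it contains a ball of radius $R$ and area at least $\pi R^2-4R^3/W$.
\end{Pro}
\begin{proof}
The quadrilateral bounds a compact disc $Q\subset M$. By uniformization and the Riemann--Carath\'eodory mapping theorem there are a rectangle $P=(0,\alpha)\times(0,\beta)$ and a homeomorphism $\bar P\to Q$ which maps sides to sides and is conformal on $P$. We identify $P$ with its image and write $g=\rho^2|\mathrm{d}z|^2$. The integral $E:=\int_P\rho\dd x$ is finite, because $\int_P\rho^2\dd x\le\Area(Q)$. All horizontal and vertical chords of $P$ have $g$-length at least $W$. So by Fubini's theorem
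\begin{equation}\label{eq:E}
E\ge W\max\{\alpha,\beta\}\ge\tfrac12W(\alpha+\beta).
\end{equation}

Let $\mathcal C$ be the set of oriented chords of $P$. We give it the measure $\mathrm{d}c=\mathrm{d}\theta\dd p$, where $\theta\in[0,2\pi)$ is the direction of the chord and $p$ is the signed distance of its line from the origin. Let $L(c)$ be the $g$-length of $c$. By Cauchy's formula and Fubini's theorem,
\begin{equation}\label{eq:chords}
\int_{\mathcal C}\mathrm{d}c=4(\alpha+\beta),\qquad\int_{\mathcal C}L(c)\dd c=2\pi E.
\end{equation}
In particular $L(c)<\infty$ for almost every $c$.

For $x\in P$ let $D(x)\subset B(x,R)$ be the set of those $y\in P$ for which the straight segment $[x,y]$ has $g$-length less than $R$. Computing the area of $D(x)$ in polar coordinates around $x$ gives
\begin{equation}\label{eq:I}
\int_P\rho(x)\Area_gD(x)\dd x=\int_{\mathcal C}I(c)\dd c,
\end{equation}
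where, with $c$ parametrized by Euclidean arc length,
\[
I(c):=\iint\rho(c(t_0))\,\rho(c(t_1))^2\,(t_1-t_0)\dd t_0\dd t_1.
\]
The last integral runs over those $t_0<t_1$ for which $c|_{[t_0,t_1]}$ has $g$-length less than~$R$.

Fix a chord $c$ with $L:=L(c)<\infty$. We reparametrize it by $g$-arc length $s\in(0,L)$ and write $r(s)$ for the value of $\rho$ at the parameter $s$. Then $t_1-t_0=\int_{s_0}^{s_1}r(s)^{-1}\dd s$. So $I(c)$ is the integral of $r(s_1)/r(s)$ over all triples $0<s_0<s<s_1<L$ with $s_1-s_0<R$. We set $\delta:=s_1-s$ and integrate out $s_0$. For $c$ and for the reversed chord $\bar c$ this gives
\begin{align*}
I(c)&=\int_0^R\int_0^{(L-\delta)^+}\frac{r(s+\delta)}{r(s)}\,\min\{s,R-\delta\}\dd s\dd\delta,\\
I(\bar c)&=\int_0^R\int_0^{(L-\delta)^+}\frac{r(s)}{r(s+\delta)}\,\min\{L-\delta-s,R-\delta\}\dd s\dd\delta.
\end{align*}
For $h>0$ and $l\in\R$ we have
\[
\int_0^{l^+}\min\{s,l-s,h\}\dd s\ge h(l-h).
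\]
Indeed equality holds if $l\ge2h$, and otherwise the left side equals $(l^+)^2/4$. We apply this with $l=L-\delta$ and $h=R-\delta$. Since $q+q^{-1}\ge2$ for $q>0$, we obtain
\[
\frac{I(c)+I(\bar c)}2\ge\int_0^R(R-\delta)(L-R)\dd\delta=\frac{R^2}2\,(L-R).
\]
Reversal of chords preserves $\mathrm{d}c$. So \eqref{eq:I}, \eqref{eq:chords} and \eqref{eq:E} yield
\[
\frac1E\int_P\rho(x)\Area_gD(x)\dd x\ge\frac{R^2}{2E}\big(2\pi E-4R(\alpha+\beta)\big)\ge\pi R^2-\frac{4R^3}{W}.
\]
The left side is an average of the areas of the sets $D(x)$, and the claim follows.
\end{proof}

\subsection{Level sets of the distance function}
\begin{proof}[Proof of Theorem~\ref{thm:open}]
Choose $W>4R/(\pi\varepsilon)$ and $\eta\in(0,W/2)$ such that $3W+4\eta\le4R/\varepsilon$. This is possible because $\pi>3$. By Proposition~\ref{pro:quad} and our assumption, $M$ contains no $W$-wide quadrilateral.

Fix $o\in M$ and a Morse function $f:M\to\R$ with $|f-d(o,\cdot)|\le\eta$. Then $f$ is proper, and the components of its level sets are path connected. We claim that each of them has diameter at most $3W+4\eta$.

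Otherwise some level set $f^{-1}(r)$ contains a path $A_1$ whose endpoints $z,z'$ have distance greater than $3W+4\eta$. The numbers $d(o,z)$ and $d(o,z')$ differ by at most $2\eta$ and their sum exceeds $3W+4\eta$. So both exceed $W+2\eta$. Choose shortest paths from $z$ and from $z'$ to $o$. Let $A_2$ and $A_4$ be their initial segments of length $W+2\eta$, and let $A_3$ be the union of the two remaining segments. Then
\[
d(A_2,A_4)\ge d(z,z')-2(W+2\eta)\ge W.
\]
The distance from $o$ is at least $r-\eta$ on $A_1$ and at most $r-\eta-W$ on $A_3$. Hence also $d(A_1,A_3)\ge W$. Each of $A_1$ and $A_3$ contains a simple arc from $A_2$ to $A_4$ which meets $A_2\cup A_4$ only in its endpoints. Joining these two disjoint arcs by subsegments of $A_2$ and $A_4$, we obtain a $W$-wide quadrilateral. This contradiction proves the claim.

The fibers of the projection of $M$ to the Reeb graph of $f$ are the components of the level sets. So the Urysohn width of $M$ is at most $4R/\varepsilon$.

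Finally suppose that $M$ is uniformly contractible. Then $M$ is homeomorphic to the plane. Choose $r'$ such that every ball of radius $5R/\varepsilon$ is contractible within the concentric ball of radius $r'$, and let $r>r'+\eta$ be a regular value of $f$. The outer boundary of the component of $\{f\le r\}$ containing $o$ is a circle $c\subset f^{-1}(r)$ which winds around~$o$. Let $z\in c$. By the claim $c$ lies in $B(z,5R/\varepsilon)$, so it is contractible in $B(z,r')$. But this ball does not contain $o$, a contradiction.
\end{proof}

\end{document}
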